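\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{conj*}{Double Soul Conjecture}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\PP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ann}{Ann}

\title{The group $E_7$ and the classification of Lie groups that are double disk bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the compact exceptional Lie group $E_7$ is not a union of two disk bundles, and we determine which compact connected Lie groups are. This settles a problem left open by DeVito, Galaz-Garc\'ia and Kerin. It follows that Grove's Double Soul Conjecture fails for the simply connected biquotients of $E_7$, among them a Hermitian symmetric space of dimension $54$. The proof examines supports of modules over the homology of the loop space, one prime at a time. The decisive obstruction for $E_7$ is a secondary cohomology operation at the prime two.
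\end{abstract}

A closed smooth manifold is a \textbf{double disk bundle} if it arises from two linear disk bundles of positive rank over closed manifolds by gluing along a diffeomorphism of their boundaries. Spheres are examples, and so is every simply connected closed manifold with an action of cohomogeneity one. Our main result is:

\begin{thm}\label{thm:E7}
The compact simply connected Lie group $E_7$ is not a double disk bundle.
\end{thm}

The question comes from a conjecture of Grove and from a theorem of DeVito, Galaz-Garc\'ia and Kerin. We recall both, and then state the consequences for biquotients.

The conjecture proposes a compact counterpart to the Soul Theorem of Cheeger and Gromoll.

\begin{conj*}[Grove \cite{Grove}]
Every closed simply connected manifold of non-negative sectional curvature is a double disk bundle.
\end{conj*}

DeVito \cite{DeVito} showed that the hypothesis on the fundamental group cannot be dropped. On the positive side, DeVito, Galaz-Garc\'ia and Kerin verified the conjecture for all positively curved examples known at the time \cite[Theorem~3.3]{DGK}. They also treated most Lie groups:

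\begin{thm*}[{DeVito--Galaz-Garc\'ia--Kerin \cite[\S\,3]{DGK}}]
A compact connected Lie group whose Lie algebra is not a sum of copies of $\mathfrak e_7$ and $\mathfrak e_8$ is a double disk bundle.
\end{thm*}

Their decompositions come from actions of cohomogeneity one. By work of Kollross \cite{Kollross}, the bi-invariant metrics on $E_7$ and $E_8$ admit no such isometric action, and it is recorded in \cite[\S\,3]{DGK} as unknown whether these groups have a decomposition of any kind.

Decompositions pull back along fibre bundles, so Theorem~\ref{thm:E7} passes to quotients.

\begin{cor}\label{cor:biquotients}
No biquotient of $E_7$ is a double disk bundle. In particular, the Double Soul Conjecture fails for the $54$-dimensional Hermitian symmetric space $E_7/(E_6\cdot S^1)$, and for the symmetric spaces $E_7/(\mathrm{Spin}(12)\cdot\mathrm{Sp}(1))$ and $E_7/(\mathrm{SU}(8)/\{\pm1\})$.
\end{cor}

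In Section~\ref{sec:app} we also determine which generalised flag manifolds are double disk bundles.

\bigskip

Theorem~\ref{thm:E7} will be proved in a stronger form. The obstruction depends only on the homotopy type, and it survives products with $E_7$ and with $E_8$.

\begin{thm}\label{thm:general}
Let $G$ be a non-empty product of copies of $E_7$ and $E_8$. No closed manifold homotopy equivalent to $G$ is a double disk bundle.
\end{thm}

\begin{cor}\label{cor:classification}
A compact connected Lie group is a double disk bundle if and only if its Lie algebra is not a sum of copies of $\mathfrak e_7$ and $\mathfrak e_8$.
\end{cor}

The plan of the proof resembles that of Zibrowius's extension of Steinberg's Theorem \cite{Zibrowius}. There, a condition on the relative position of two subgroups of $G$ is turned into a condition on the supports of two finitely generated modules over the representation ring, and Tor groups are then examined prime by prime. Here the two subgroups are replaced by the bases $B_\pm$ of the two disk bundles, and the representation ring by the Pontryagin ring $R=H_*(\Omega G;\FF_p)$. The modules are the homology groups of the homotopy fibres of $B_\pm\to G$, that is, the duals of $\Tor^{C^*G}(\FF_p,C^*B_\pm)$. These groups are periodic, as Grove and Halperin \cite{GH} showed, and they are finitely generated over $R$. So their support is never just the origin. We obtain a contradiction by finding a prime $p$ at which it is. Supports over loop space homology have been used before in other contexts; see for example \cite{BGS}.

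Steenrod operations at the primes $5$, $7$, $11$ and $13$ leave only six possible periods (Proposition~\ref{prop:periods}). Periods $1$ and $2$ fall to a divisibility argument. Periods $29$ and $58$, which belong to $E_8$, lead to incompatible conditions at the primes $3$ and $5$. Periods $17$ and $34$, which belong to $E_7$, are the hard case. There the corresponding condition appears only at the prime $2$, and it says that a certain class $x_9^2\in H^{18}(E_7;\FF_2)$ vanishes on one of the bases. The analogous situation does occur for $G_2$, where $x_3^2$ is pulled back from $S^6$. To exclude it for $E_7$, we show that a secondary operation carries $x_9^2$ to an indecomposable class of degree $27$ (Proposition~\ref{prop:secondary}).

\renewcommand{\contentsname}{Overview}
{\small\tableofcontents}

\section{Loop homology rings}

In this section $E$ denotes $E_7$ or $E_8$, and $h$ denotes its Coxeter number, $18$ or $30$. Subscripts on cohomology classes indicate degrees.

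\subsection{The groups $E_7$ and $E_8$}

The exponents $e$ of $E_7$ are $1,5,7,9,11,13,17$, and those of $E_8$ are $1,7,11,13,17,19,23,29$. With coefficients in $\QQ$ or $\FF_p$, the algebra $A=H^*(E)$ is exterior on generators $x_{2e+1}$, except in five cases (\cite[Chapter~VII]{MTbook}, \cite[Theorem~1]{DZ}):
\begin{align*}
H^*(E_7;\FF_2)&=\FF_2[x_3,x_5,x_9]/(x_3^4,x_5^4,x_9^4)\otimes\Lambda(x_{15},x_{17},x_{23},x_{27}),\\
H^*(E_8;\FF_2)&=\FF_2[x_3,x_5,x_9,x_{15}]/(x_3^{16},x_5^8,x_9^4,x_{15}^4)\otimes\Lambda(x_{17},x_{23},x_{27},x_{29}),\\
H^*(E_7;\FF_3)&=\FF_3[x_8]/(x_8^3)\otimes\Lambda(x_3,x_7,x_{11},x_{15},x_{19},x_{27},x_{35}),\\
H^*(E_8;\FF_3)&=\FF_3[x_8,x_{20}]/(x_8^3,x_{20}^3)\otimes\Lambda(x_3,x_7,x_{15},x_{19},x_{27},x_{35},x_{39},x_{47}),\\
H^*(E_8;\FF_5)&=\FF_5[x_{12}]/(x_{12}^5)\otimes\Lambda(x_3,x_{11},x_{15},x_{23},x_{27},x_{35},x_{39},x_{47}).
\end{align*}
We use three further classical facts.

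\begin{itemize}
\item[(F1)] We have $\pi_i(E)=0$ for $4\le i\le10$, and $\pi_{14}(E_7)=0$ \cite{Kachi,Mimura}.

\item[(F2)] Modulo decomposables, $\PP^1x_i$ is a non-zero multiple of $x_{i+2p-2}$ for the following pairs $(p,i)$ \cite{MT,MNT,DZ}:
\begin{align*}
E_7&:\ (5,19),\ (5,27),\ (7,23),\ (11,15),\ (13,11);\\
E_8&:\ (5,27),\ (7,23),\ (7,47),\ (11,15),\ (11,39).
\end{align*}

\item[(F3)] At the prime $2$ we can take $x_5=\Sq^2x_3$, $x_9=\Sq^4x_5$ and $x_{17}=\Sq^8x_9$. Modulo decomposables, $\Sq^2x_{15}=x_{17}$ and $\Sq^4\Sq^8x_{15}=x_{27}$. The inclusion $E_7\subset E_8$ preserves $x_3$, and hence $x_9$ \cite{MTbook,DZ}.
\end{itemize}

The classes $x_3,x_5,x_9,x_{17}$ are pulled back from the corresponding generators $\iota_3,\iota_5,\iota_9,\iota_{17}$ of $H^*(K(\ZZ,3);\FF_2)$. For these, the Adem relations give $\Sq^1\iota_{17}=\iota_9^2$ and
\begin{equation}\label{eq:Sq}
\begin{gathered}
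\Sq\,\iota_3=\iota_3+\iota_5+\iota_3^2,\qquad
\Sq\,\iota_5=\iota_5+\iota_3^2+\iota_9+\iota_5^2,\\
\Sq\,\iota_9=\iota_9+\iota_5^2+\iota_{17}+\iota_9^2 .
\end{gathered}
\end{equation}

\begin{lem}\label{lem:list}
The non-zero classes in $H^*(E_7;\FF_2)$ of degree $1,\dots,18$ that are annihilated by $\Sq^1$ and $\Sq^2$ are
\[
x_3^2,\quad x_5^2,\quad x_3^2x_5,\quad x_3^2x_9+x_5^3,\quad x_3^2x_5^2,\quad x_9^2 .
\]
The operation $\Sq^4$ is non-zero on $x_3^2$ and on $x_3^2x_5$.
\end{lem}

\begin{proof}
A class that involves $x_{15}$ or $x_3x_{15}$ is not annihilated by $\Sq^2$, because $x_{17}$ or $x_5x_{15}$ appears in its image. The other monomials in this range, by degree, are
\begin{gather*}
x_3;\ \ x_5;\ \ x_3^2;\ \ x_3x_5;\ \ x_9,x_3^3;\ \ x_5^2;\ \ x_3^2x_5;\ \ x_3x_9;\ \ x_3x_5^2;\ \ x_5x_9,x_3^3x_5;\\
x_3^2x_9,x_5^3;\ \ x_3^2x_5^2;\ \ x_{17},x_3x_5x_9;\ \ x_9^2,x_3^3x_9,x_3x_5^3 .
\end{gather*}
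By \eqref{eq:Sq}, the kernel of $\Sq^1$ on their span has as a basis the six listed classes together with $x_3$, $x_3^3$, $x_3x_5^2$, $x_3^3x_5$ and $x_3^3x_9+x_3x_5^3$. The operation $\Sq^2$ kills the six, and it sends the other five to $x_5$, $x_3^2x_5$, $x_5^3$, $x_3^2x_5^2$ and $x_3^2x_5x_9$. Finally, $\Sq^4x_3^2=x_5^2$ and $\Sq^4(x_3^2x_5)=x_3^2x_9+x_5^3$.
\end{proof}

\subsection{Generators and the bar construction}

Let $k$ be a field and let $\cA$ be a cochain algebra of $E$. By the theorem of Eilenberg and Moore, $H^*(\Omega E;k)$ is the cohomology of the reduced bar construction on $\cA$. This complex is spanned by words $[c_1|\cdots|c_s]$ of degree $\sum(|c_i|-1)$. Filtering by length gives a spectral sequence of Hopf algebras that starts from $\Tor^A_s(k,k)$; see \cite[Chapters~7 and~8]{McCleary}. A word $[c]$ with $c$ a cocycle represents the suspension $\sigma c$. The suspension kills decomposables and commutes with Steenrod operations.

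\begin{lem}\label{lem:generators}
The ring $H_*(\Omega E;\ZZ)$ is commutative, torsion-free and concentrated in even degrees. For $k=\QQ$ or $\FF_p$, the primitives of $H^*(\Omega E;k)$ have a basis consisting of the suspensions of the odd-degree generators of $A$ and of one transpotence class of degree $ni-2$ for each relation $x_i^n=0$ with $n>2$.
\end{lem}

\begin{proof}
The first statement is due to Bott \cite{Bott}. The second is the standard description of the primitives in the loop space of an $H$-space; see \cite[\S\,29]{Kane}. Explicit computations for the torsion primes $2$ and $5$ are in \cite{KK,HHK}.
\end{proof}

These primitives are dual to the indecomposables of $H_*(\Omega E;k)$. So this ring is noetherian, with one generator of degree $2e$ for each $e$ in the following table.
\begin{equation}\label{eq:degrees}
\begin{array}{lll}
\toprule
k & E_7 & E_8\\
\midrule
\FF_2 & 1,2,4,5,7,8,9,11,13,17 & 1,2,4,7,8,11,13,14,17,19,23,29\\
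\FF_3 & 1,3,5,7,9,11,13,17 & 1,3,7,9,11,13,17,19,23,29\\
\FF_5 & \text{exponents} & 5\text{ and the exponents}\\
\text{other} & \text{exponents} & \text{exponents}\\
\bottomrule
\end{array}
\end{equation}
Over $\FF_2$, the primitive of degree $34$ is, for both groups, the transpotence of the relation $x_9^4=0$. It is detected by $[x_9^2|x_9^2]\in\Tor_2^A(k,k)$. By (F3) it is preserved by restriction to $E_7$. Dually,
\begin{equation}\label{eq:34}
\begin{gathered}
H_{34}(\Omega E_7;\FF_2)\to H_{34}(\Omega E_8;\FF_2)\\
\text{is onto modulo decomposables.}
\end{gathered}
\end{equation}

Call $(E,p,m)$ a \textbf{critical triple} if it is $(E_7,2,9)$, $(E_8,3,20)$ or $(E_8,5,12)$. In these cases the generator of degree $2h-2$ comes from a relation on $x_m$. Let
\[
q\colon A\longrightarrow \bar A=\FF_p[x_m]/(x_m^{2h/m})
\]
be the homomorphism that kills the other generators. Note that $q$ vanishes in all degrees not divisible by $m$.

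\begin{lem}\label{lem:symbol}
Let $(E,p,m)$ be a critical triple, and let $\omega\in H^{2h-2}(\Omega E;\FF_p)$ be a non-zero primitive. Then $\omega$ is not a suspension. If $\omega$ is represented by a cycle $\sum[c_i|c_i']$ whose entries are cocycles, then $q(c_i)\ne0$ and $q(c_i')\neq0$ for some $i$.
\end{lem}

\begin{proof}
The algebra $A$ has no generator of degree $2h-1$, which gives the first claim. By the K\"unneth theorem, $\Tor_2^A(k,k)$ has a basis consisting of one class for each defining relation $x_i^n=0$ and one product $\sigma x_i\cdot\sigma x_j$ for each pair of distinct generators. Consider the kernel of $\Tor_2^A\to\Tor_2^{\bar A}$ in internal degree $2h$. By inspection, it is zero for $E_8$ and is spanned by $\sigma x_9\cdot\sigma x_{27}$ for $E_7$. Suppose the second claim fails. Then the leading term of $\omega$ lies in this kernel. As there are no non-zero suspensions in degree $2h-2$, it follows that $\omega=0$ or $\omega=\sigma x_9\cdot\sigma x_{27}$. But the product of two non-zero primitives of different degrees is not primitive.
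\end{proof}

\subsection{A secondary relation in $E_7$}

Coefficients in this subsection are $\FF_2$. We need the following consequences of the Adem relations:
\begin{align}
\Sq^8\Sq^8&=\Sq^{12}\Sq^4+\Sq^{14}\Sq^2+\Sq^{15}\Sq^1,\label{eq:A1}\\
\Sq^{12}&=\Sq^4\Sq^8+\Sq^{10}\Sq^2+\Sq^{11}\Sq^1,\label{eq:A2}\\
\Sq^{10}&=\Sq^4\Sq^2\Sq^4+\Sq^8\Sq^2+\Sq^4\Sq^5\Sq^1,\label{eq:A3}\\
\Sq^8\Sq^2&=\Sq^2\Sq^8+\Sq^4\Sq^2\Sq^4+(\Sq^9+\Sq^4\Sq^5)\Sq^1.\label{eq:A4}
\end{align}
Relation \eqref{eq:A4} is the one that underlies the secondary operation $\Phi_{1,3}$ of Adams \cite{Adams}. The next proposition is a concrete form of the statement that $\Phi_{1,3}(x_9^2)=x_{27}$ modulo decomposables.

\begin{prop}\label{prop:secondary}
Let $j\colon B\to E_7$ be a map with $j^*(x_9^2)=0$. Then there are a decomposable class $x\in H^{27}(E_7)$ and classes $c_i\in H^i(B)$ such that
\[
j^*(x_{27}+x)=\Sq^8c_{19}+\Sq^2c_{25}+\Sq^4\Sq^2c_{21}+(\Sq^9+\Sq^4\Sq^5)c_{18}.
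\]
\end{prop}

\begin{proof}
Let $f\colon E_7\to K=K(\ZZ,3)$ represent a generator. Using mapping cylinders, we regard $B\subset E_7\subset K$. In degrees at most $27$, the image of $f^*$ is the subalgebra generated by $x_3,x_5,x_9,x_{17}$. So $f^*$ is onto in degrees at most $17$, except in degree $15$, where $x_{15}$ spans the cokernel. In degree $27$ its image consists of decomposables.

The kernel of $f^*$ in degree $12$ is spanned by $\iota_3^4$. Hence $H^{12}(K,E_7)$ has a unique non-zero element $\kappa$, and $\kappa$ maps to $\iota_3^4$. By \eqref{eq:Sq},
\[
\Sq(\iota_3^4)=\iota_3^4+\iota_5^4+\iota_3^8 .
\]
Thus $\Sq^1\kappa$, $\Sq^2\kappa$ and $\Sq^4\kappa$ lie in the image of the connecting homomorphism $\delta$. It follows that $\Sq^1\kappa=\Sq^2\kappa=0$, and that $\Sq^4\kappa$ is $0$ or $\delta x_{15}$.

We claim that $\Sq^4\kappa\neq0$. By (F1) the pair $(K,E_7)$ is $11$-connected, so $\kappa$ is non-zero on some element $g\in\pi_{12}(K,E_7)\cong\pi_{11}(E_7)$. Since $\pi_{14}(E_7)=0$, the map $g$ extends over $Y=S^{11}\cup_\nu e^{15}$, where $\nu$ is the Hopf map. The composite $Y\to K$ is null-homotopic, so we obtain a map of pairs $(CY,Y)\to(K,E_7)$. It pulls $\kappa$ back to the generator of $H^{12}(\Sigma Y)$, on which $\Sq^4$ is non-zero. This proves the claim.

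Now \eqref{eq:A1} gives
\[
\Sq^8\Sq^8\kappa=\delta(\Sq^{12}x_{15}).
\]
The classes $\Sq^1x_{15}$ and $\Sq^2x_{15}$ lie in the image of $f^*$. So \eqref{eq:A2} and (F3) show that $\Sq^{12}x_{15}=x_{27}$ modulo decomposables.

Since $j^*(x_9^2)=0$, there is a class $z\in H^{18}(K,B)$ that maps to $\iota_9^2$. We have
\[
\Sq(\iota_9^2)=\iota_9^2+\iota_5^4+\iota_{17}^2+\iota_9^4 .
\]
Write $\kappa_B$ for the image of $\kappa$ in $H^{12}(K,B)$. Then $\Sq^2z$ and $\Sq^8\kappa_B$ both map to $\iota_5^4$, while $\Sq^1z$, $\Sq^4z$ and $\Sq^8z$ map to zero. So there are classes $c_i\in H^i(B)$ with
\[
\Sq^2z=\Sq^8\kappa_B+\delta c_{19},\quad \Sq^1z=\delta c_{18},\quad \Sq^4z=\delta c_{21},\quad \Sq^8z=\delta c_{25}.
\]
Applying \eqref{eq:A4} to $z$, we find that
\[
j^*\Sq^{12}x_{15}+\Sq^8c_{19}+\Sq^2c_{25}+\Sq^4\Sq^2c_{21}+(\Sq^9+\Sq^4\Sq^5)c_{18}
\]
lies in the kernel of $\delta$. This kernel is $j^*f^*H^{27}(K)$, and the proposition follows.
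\end{proof}

\section{Splittings}

In the proof we restrict a decomposition of a product to one of its factors. The restriction is no longer a decomposition of a manifold, so we begin by isolating the homotopy-theoretic structure.

\subsection{Reduction to homotopy pushouts}

\begin{defn}
A \textbf{splitting} of type $(a,b)$ of a simply connected space $X$ presents $X$ as the homotopy pushout of connected spaces $B_-\leftarrow L\to B_+$. Here $L\to B_-$ and $L\to B_+$ are required to be equivalent to the sphere bundles of real vector bundles $\xi_-$ and $\xi_+$, of ranks $a\geq2$ and $b\ge2$. The splitting is \textbf{finite} if $B_\pm$ are finite complexes, and \textbf{orientable} if both $\xi_\pm$ are orientable.
\end{defn}

We write $j_\pm\colon B_\pm\to X$ for the structure maps, and $F_\pm$ and $F$ for the homotopy fibres of $B_\pm\to X$ and $L\to X$. These fibres are connected, and $\Omega X$ acts on them.

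Homotopy pushouts are preserved by homotopy pullback \cite{Mather}. So a splitting can be pulled back along any map $X'\to X$ of simply connected spaces. This changes neither the type nor the fibres. It does not change the orientability of $\xi_\pm$ either, since $\pi_1(F_\pm)\to\pi_1(B_\pm)$ is onto.

\begin{lem}\label{lem:reduction}
A simply connected double disk bundle $M$ has a finite splitting.
\end{lem}

\begin{proof}
Closed hypersurfaces in $M$ are two-sided. So every component of rank one of either disk bundle is a product $B\times[-1,1]$. All other components have connected boundary. The components are therefore glued in a chain or in a cycle, and a cycle would make $M$ fibre over the circle. Absorbing the products into a collar leaves two disk bundles of rank at least two over connected manifolds.
\end{proof}

\subsection{Supports}

Let $X$ be a product of copies of $E_7$ and $E_8$, with a splitting of type $(a,b)$. Let $k$ be a field or $\ZZ$. Unless the splitting is orientable, assume that $k$ is a field of characteristic other than $2$. Put
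\[
R=H_*(\Omega X;k),\qquad N_\pm=H_*(F_\pm;k),\qquad N=N_-\oplus N_+ .
\]
Let $e_\pm\in N_\pm$ be the generator of degree zero, and let $\tilde N_\pm$ be the part of positive degree. Set $a'=a$ if $\xi_-$ is orientable and $a'=2a$ otherwise. Define $b'$ in the same way from $\xi_+$.

The next lemma is the computation of Grove and Halperin \cite[\S\,1]{GH}, with the $R$-action recorded.

\begin{lem}\label{lem:periodicity}
There are isomorphisms of $R$-modules $N_+\cong\tilde N_-$ and $N_-\cong\tilde N_+$, which raise degrees by $b'-1$ and $a'-1$ respectively. If $\xi_-$ is not orientable, then $b=2$ and $a$ is even, and similarly for $\xi_+$.
\end{lem}

\begin{proof}
Let $o_\pm$ be the orientation system of $\xi_\pm$. The homotopy pushout of $F_-\leftarrow F\to F_+$ is the path space $PX$, which is contractible. Excision and the Thom isomorphism give
\[
\tilde H_i(F_+;k)\cong H_{i+1}(PX,F_+;k)\cong H_{i+1-a}(F_-;o_-),
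\]
and symmetrically for $F_-$. These maps are $R$-linear, because the Thom class is pulled back from the base and $R$ is concentrated in even degrees. This settles the orientable case.

Suppose that $o_-$ is non-trivial. By van Kampen's theorem, $\pi_1(B_-)$ is normally generated by the image of $\pi_1$ of a fibre of $L\to B_+$. Hence $b=2$, and $o_-$ is non-trivial on the fibres of the circle bundle $F\to F_+$. It follows that $H_*(F;o_-)=0$. By the Gysin sequence of $F\to F_-$, the cap product with the twisted Euler class of $\xi_-$ is then an $R$-linear isomorphism $H_i(F_-;o_-)\cong H_{i-a}(F_-;k)$. In particular this Euler class is not $2$-torsion, so $a$ is even.
\end{proof}

Composing the two isomorphisms gives an injective $R$-linear endomorphism $\pi$ of $N_-$, of degree $a'+b'-2$. As a $k[\pi]$-module, $N_-$ is free on two generators, of degrees $0$ and $b'-1$. The same holds for $N_+$, with $a'$ in place of $b'$. Every homogeneous basis element of $N_\pm$ generates a shifted copy of $Re_-$ or of $Re_+$. Hence
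\begin{equation}\label{eq:ann}
re_-=re_+=0\quad\Longrightarrow\quad rN=0 .
\end{equation}

\begin{defn}
The \textbf{period} of the splitting is $d=a'+b'-2$ if $a'\ne b'$, and $d=a'-1$ if $a'=b'$. For $k=\FF_p$, let $J\subset R$ be the radical of $\Ann_RN$. The splitting is \textbf{essential at $p$} if $J\neq R_{>0}$, that is, if the support of $N$ is larger than the origin.
\end{defn}

\begin{prop}\label{prop:supports}
Let $k=\FF_p$.
\begin{enumerate}
\item[(a)] A finite splitting of $X$ is essential at $p$, and so is its restriction to at least one simple factor of $X$.
\item[(b)] A homogeneous element of $R$ whose degree is not divisible by $d$ lies in $J$.
\item[(c)] The ideal $J$ is stable under the dual Steenrod operations.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Filter $F_\pm$ by the preimages of the skeleta of $B_\pm$. The homology of each subquotient is a free $R$-module of finite rank, and $R$ is noetherian. So $N$ is finitely generated. As $N$ is infinite-dimensional, so is $R/\Ann N$, and therefore $J\ne R_{>0}$. For the second claim, note that $R$ is the tensor product of the loop homology rings of the factors.

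(b) If $a'=b'$, then $N$ is concentrated in degrees divisible by $d$, so such an element $r$ acts as zero. If $a'\neq b'$, then $N_-$ is concentrated in degrees congruent to $0$ or $b'-1$ modulo $d$. If $r^2N_-\neq0$, then $r$ interchanges these two residue classes. This forces $2(b'-1)=d$, hence $a'=b'$, a contradiction. The same argument applies to $N_+$.

(c) The total dual operation $\PP_*$ is bijective on $N$ and is a ring automorphism of $R$. The Cartan formula gives $\PP_*(rn)=\PP_*(r)\PP_*(n)$. So $\PP_*$ preserves $\Ann N$ and its radical $J$. Since $J$ is homogeneous, each component of $\PP_*$ preserves it too.
\end{proof}

\subsection{Alternating words}\label{sec:words}

Now let $X=E$ and $k=\FF_p$, and suppose that the splitting is orientable. The Thom isomorphism gives a long exact sequence of $A$-modules
\begin{equation}\label{eq:les}
H^{i-b}(B_+)\xrightarrow{\;j_{+!}\;}A^i\xrightarrow{\;j_-^*\;}H^i(B_-)\xrightarrow{\;\partial\;}H^{i+1-b}(B_+)\xrightarrow{\;j_{+!}\;}A^{i+1}.
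\end{equation}
There is a second such sequence, with the signs and the ranks exchanged. Put $t_\pm=j_{\pm!}(1)$.

Cover the double mapping cylinder by open sets $U_\pm\simeq B_\pm$ with $U_-\cap U_+\simeq L$, and place the base point in the intersection. Let $\cA$ be the algebra of normalised cochains on those simplices that lie in $U_-$ or in $U_+$. Choose cocycles $u_\pm\in\cA$ that vanish on $U_\mp$ and represent the Thom classes of $\xi_\pm$. They represent $t_\pm$ in $A$, and
\[
u_+u_-=u_-u_+=0 .
\]
Hence every \textbf{alternating word} $[\cdots|u_+|u_-|u_+|\cdots]$ is a cycle in the bar construction.

\begin{lem}\label{lem:words}
The space $H^*(F_-)$ has a basis whose restrictions to $\Omega E$ are represented by the empty word and the alternating words that end in $u_+$. The symmetric statement holds for $F_+$.
\end{lem}

\begin{proof}
Let $\cA_\pm=C^*(U_\pm)$, and let $\mathcal I$ be the kernel of $\cA\to\cA_-$. The two-sided bar construction $B(k,\cA,\cA_\pm)$ computes $H^*(F_\pm)$, and $B(k,\cA,\cA)$ computes the cohomology of a point. By the Thom isomorphism, $c\mapsto cu_+$ is a quasi-isomorphism of left $\cA$-modules $\cA_+\to\mathcal I$. So the connecting homomorphism gives
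\[
\tilde H^i(F_-)\cong H^{i+1}B(k,\cA,\mathcal I)\cong H^{i+1-b}(F_+).
\]
If $w$ is empty or is an alternating word ending in $u_-$, this isomorphism takes $[w|u_+]1$ to $\pm[w]1$. The lemma follows by induction on the degree, for both signs at once.
\end{proof}

\begin{prop}\label{prop:words}
Let $(E,p,m)$ be a critical triple. Consider an orientable splitting of $E$ of period $h-1$ or $2h-2$ that is essential at $p$. Then $a+b=2h$ or $a+b=h+1$. Moreover:
\begin{enumerate}
\item[(a)] If $a+b=2h$, then $q(t_-)\neq0$ and $q(t_+)\ne0$.
\item[(b)] Suppose that $a+b=h+1$, that $t_-=0$ and that $m\nmid b$. Then there is a class $\theta\in H^{a-1}(B_+)$ with $\partial\theta=1$ and $q(j_{+!}\theta)\neq0$. In particular, $m\mid h$.
\end{enumerate}
\end{prop}

\begin{proof}
The assumption on the period leaves three possibilities: $a=b=2h-1$, or $a+b=2h$, or $a+b=h+1$. By \eqref{eq:degrees} and Proposition~\ref{prop:supports}(b), all generators of $R$ lie in $J$, except possibly the one of degree $2h-2$. That one is not in $J$, since the splitting is essential. By \eqref{eq:ann} it acts non-trivially on one of $e_\pm$, which we call $e$. By Lemma~\ref{lem:words}, the functional $r\mapsto re$ on $R_{2h-2}$ is, up to a non-zero scalar, the class $\omega\neq0$ of an alternating word. In the three cases this word has length $1$, $2$ and $4$.

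The class $\omega$ is primitive. Indeed, let $r\in R_{2h-2}$ be decomposable, so that $r\in J$. If $a=b=2h-1$, then $re=0$ because $N$ vanishes in degrees strictly between $0$ and $2h-2$. In the other cases $re=c\pi^ie$ for some scalar $c$ and some $i$, and $c=0$ because $r$ acts nilpotently.

Lemma~\ref{lem:symbol} now excludes length $1$, and it proves (a).

For (b), choose a cochain $\vartheta$ with $\delta\vartheta=u_-$. Its restriction to $U_+$ represents a class $\theta$ with $\partial\theta=1$. Both $u_+\vartheta$ and $\vartheta u_+$ are cocycles representing $\pm j_{+!}\theta$, and $\vartheta u_+\vartheta$ is a cocycle as well. In the bar construction, the differential acts as follows:
\begin{align*}
[u_+|\vartheta|u_+|u_-]&\mapsto\pm[u_+|u_-|u_+|u_-]\pm[u_+\vartheta|u_+|u_-]\pm[u_+|\vartheta u_+|u_-],\\
[u_+\vartheta|u_+|\vartheta]&\mapsto\pm[u_+\vartheta|u_+|u_-]\pm[u_+\vartheta u_+|\vartheta]\pm[u_+\vartheta|u_+\vartheta],\\
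[u_+|\vartheta u_+|\vartheta]&\mapsto\pm[u_+|\vartheta u_+|u_-]\pm[u_+\vartheta u_+|\vartheta]\pm[u_+|\vartheta u_+\vartheta].
\end{align*}
So $[u_+|u_-|u_+|u_-]$ is homologous to a cycle
\[
\pm[u_+\vartheta|u_+\vartheta]\pm[u_+|\vartheta u_+\vartheta]+c\,[u_+\vartheta u_+|\vartheta]
\]
for some scalar $c$. The part of length two of its differential is $\pm c\,[u_+\vartheta u_+|u_-]$. This must vanish, so the last summand of the cycle is zero. The other alternating word of length four is homologous to the mirror image of this expression. Since $m\nmid b$, we have $q(t_+)=0$. So Lemma~\ref{lem:symbol} gives $q(j_{+!}\theta)\ne0$. This class has degree $a+b-1=h$.
\end{proof}

\section{The proof}

Let $G$ be a non-empty product of copies of $E_7$ and $E_8$. Suppose that a closed manifold homotopy equivalent to $G$ is a double disk bundle. By Lemma~\ref{lem:reduction} we obtain a finite splitting of $G$, which we fix. Let $(a,b)$ be its type and $d$ its period. We first restrict the possible values of $d$, and then exclude them in order of increasing difficulty.

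\begin{prop}[possible periods]\label{prop:periods}
The splitting is orientable, and $d$ is one of $1,2,17,34,29,58$.
\end{prop}

\begin{proof}
By parts (a) and (b) of Proposition~\ref{prop:supports} with $p=7$, the period divides $2e$ for some exponent $e$ of $E_7$ or $E_8$. In particular, $4\nmid d$. Suppose that $d$ is divisible by one of the primes $\ell$ below, and take $p$ from the same column.
\[
\begin{array}{lccccccc}
\toprule
\ell&3&5&7&11&13&19&23\\
p&5&13&11&7&5&11&7\\
2e&18&10&14&22&26&38&46\\
2e+2p-2&26&34&34&34&34&58&58\\
\bottomrule
\end{array}
\]
Restrict to a simple factor $E$ on which the splitting is essential at $p$. Every generator of $R=H_*(\Omega E;\FF_p)$ whose degree is prime to $\ell$ lies in $J$. By \eqref{eq:degrees} there is at most one other generator, and it has the degree $2e$ shown in the table.

Suppose there is such a generator. Then $\PP^1\sigma x_{2e+1}\ne0$, by (F2) and Lemma~\ref{lem:generators}. So there is an element $r\in R_{2e+2p-2}$ for which $\PP^1_*r$ pairs non-trivially with the primitive $\sigma x_{2e+1}$. We may therefore take $\PP^1_*r$ as the generator. The degree of $r$ is prime to $\ell$, so $r\in J$, and $\PP^1_*r\in J$ by Proposition~\ref{prop:supports}(c).

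In either case $J=R_{>0}$, which is a contradiction. Hence $d$ divides $34$ or $58$.

By Lemma~\ref{lem:periodicity}, a non-orientable splitting has $\{a',b'\}=\{2,4i\}$ for some $i$, or $a'=b'=4$. Its period is then $4i$ or $3$, and both have been excluded.
\end{proof}

\begin{prop}[periods $1$ and $2$]\label{prop:small}
We have $d\neq1,2$.
\end{prop}

\begin{proof}
Otherwise $a=b=2$ or $a=b=3$. We use the rational classification of the fibre $F$ by Grove and Halperin \cite[\S\,1]{GH}, which is also reproduced in \cite{DGK}. For an orientable splitting with $a=b=2$, the fibre is rationally $S^1\times S^1\times\Omega S^3$. For $a=b=3$ it is rationally $Y\times\Omega S^{2n+1}$, where $n\in\{1,2,3,4,6\}$ and $H^*(Y;\QQ)$ is generated in degree two. In both cases $H^*(F;\QQ)$ has no indecomposables in degree $10$ or in degrees above $12$.

Work with $k=\ZZ$, so that $N$ is a free abelian group. Let $E$ be any simple factor of $G$, and put $S=H_*(\Omega E;\ZZ)$. The ring $S\otimes\QQ$ is polynomial on primitive elements $v_{2e}$. For $e>1$, the image of $v_{2e}$ under $\Omega E\to F$ is a primitive of degree $10$ or of degree at least $14$, so it is zero. By \eqref{eq:ann}, these $v_{2e}$ annihilate $N\otimes\QQ$.

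Let $v$ generate $S_2$, and let $\eta\in H^2(\Omega E;\ZZ)$ be the dual class. An element $r\in S_{2i}$ is congruent to $\langle\eta^i,r\rangle v^i/i!$ modulo the $v_{2e}$ with $e>1$. Therefore
\begin{equation}\label{eq:divided}
i!\,r\ \text{ acts on $N$ as }\ \langle\eta^i,r\rangle\,v^i .
\end{equation}
By (F1), the map $\eta\colon\Omega E\to\mathbb{CP}^\infty$ is onto on $H_{10}$. So some $r\in S_{10}$ has $\langle\eta^5,r\rangle=1$, and \eqref{eq:divided} gives $v^5N\subset5N$. Thus $v$ is a nilpotent endomorphism of each of the $\FF_5[\pi]$-modules $N_\pm/5N_\pm$. These are free of rank two, so in fact $v^2N\subset5N$.

For $i\geq2$, the exponent of $5$ in $i!$ is at most $(i-1)/4$, which is less than $\lfloor i/2\rfloor$. So \eqref{eq:divided} gives $S_{2i}N\subset5N$ for all $i\ge2$. Hence the splitting is not essential at $5$ on any factor. This contradicts Proposition~\ref{prop:supports}(a).
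\end{proof}

\begin{prop}[periods $29$ and $58$]\label{prop:E8}
We have $d\ne29,58$.
\end{prop}

\begin{proof}
Suppose otherwise. For each of $p=3$ and $p=5$, the splitting is essential on some simple factor. By \eqref{eq:degrees} and Proposition~\ref{prop:supports}(b), that factor is $E_8$. So Proposition~\ref{prop:words} applies both to $(E_8,3,20)$ and to $(E_8,5,12)$.

If $a+b=60$, part (a) shows that $a$ is divisible by $20$ and by $12$. This is impossible, as $a<60$.

Now let $a+b=31$. Neither $12$ nor $20$ divides $30$. By part (b) it therefore suffices to find a critical triple and a labelling for which $H^a(E_8;\FF_p)=0$ and $m\nmid b$. In positive degrees below $30$, the algebra $H^*(E_8;\FF_5)$ is non-zero only in degrees
\[
3,\ 11,\ 12,\ 14,\ 15,\ 18,\ 23,\ 24,\ 26,\ 27,\ 29 .
\]
No two of these numbers add up to $31$. So $p=5$ works unless $\{a,b\}$ is $\{12,19\}$ or $\{24,7\}$. In those two cases $p=3$ works, because $H^{12}(E_8;\FF_3)=H^{24}(E_8;\FF_3)=0$.
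\end{proof}

For the remaining two periods we use coefficients in $\FF_2$. Write $A=H^*(E_7)$, and note that $A^1=A^2=A^4=0$. We first describe what an essential splitting would have to look like.

\begin{lem}\label{lem:shape}
Consider an orientable splitting of $E_7$ of period $17$ or $34$ that is essential at $2$. Label it so that $a\le b$. Then:
\begin{enumerate}
\item[(a)] $j_-^*(x_9^2)=0$.
\item[(b)] $H^{19}(B_-)$ is spanned by products $j_-^*(c)\,c'$ with $c$ and $c'$ of positive degree.
\item[(c)] $H^i(F_-)=0$ for $i=18,21,25$, and the restriction $H^i(F_-)\to H^i(\Omega E_7)$ is zero for $0<i\le26$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the formulas
\[
\Sq(j_{\pm!}c)=j_{\pm!}\bigl(w(\xi_\pm)\,\Sq\,c\bigr),\qquad j_+^*t_+=w_b(\xi_+).
\]
By orientability, $\Sq^1t_\pm=0$. The sequence \eqref{eq:les} shows that
\begin{equation}\label{eq:low}
H^i(B_-)=A^i\qquad\text{for }i\le b-2 .
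\end{equation}
By Proposition~\ref{prop:words}, $a+b$ is $36$ or $19$.

\smallskip
\emph{The case $a+b=36$.} Here $q(t_\pm)\ne0$, so $a$ is $9$ or $18$. A class of degree $9$ that is killed by $\Sq^1$ is a multiple of $x_3^3$, and hence is killed by $q$. So $a=b=18$. Then $H^2(B_+)=0$, so $\Sq^2t_+=0$, and Lemma~\ref{lem:list} gives $t_+=x_9^2$. This proves (a). By \eqref{eq:les} we have $H^{19}(B_-)=j_-^*A^{19}$, and $A^{19}$ consists of decomposables. This proves (b). In positive degrees below $34$, the cohomology of $F_-$ is concentrated in the odd degree $17$. This proves (c).

\smallskip
\emph{The case $a+b=19$.} Now $2\le a\le9$ and $10\le b\le17$. We proceed in four steps.

\emph{Step 1: $t_-=0$.} By \eqref{eq:low}, $w_2(\xi_-)=w_4(\xi_-)=0$. So $\Sq^1$, $\Sq^2$ and $\Sq^4$ all kill $t_-$, and $t_-=0$ by Lemma~\ref{lem:list}.

Since $9\nmid b$, Proposition~\ref{prop:words}(b) provides $\theta\in H^{a-1}(B_+)$ with $\partial\theta=1$ such that the class
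\[
y=j_{+!}\theta\in A^{18}
\]
satisfies $q(y)\neq0$. By \eqref{eq:low}, the map $j_{-!}$ is multiplication by $t_-=0$ in degrees at most $b-2$. So the second exact sequence gives
\begin{equation}\label{eq:Bplus}
H^i(B_+)=A^i\oplus A^{i+1-a}\theta\qquad\text{for }i\le16 .
\end{equation}

\emph{Step 2: either $t_+=0$, or $(a,b)=(3,16)$ and $t_+=x_3^2x_5^2$.} The space $A^{16}$ is spanned by $x_3^2x_5^2$, so we may assume that $a\neq3$. Then $H^2(B_+)=0$ by \eqref{eq:Bplus}, and so $\Sq^2t_+=0$. If $t_+\neq0$, Lemma~\ref{lem:list} leaves three possibilities.
\begin{itemize}
\item $(a,b)=(8,11)$ and $t_+=x_3^2x_5$. Here $H^4(B_+)=0$, so $\Sq^4t_+=0$. This contradicts Lemma~\ref{lem:list}.

\item $(a,b)=(9,10)$ and $t_+=x_5^2$. Again $H^4(B_+)=0$. So $\Sq^1$, $\Sq^2$ and $\Sq^4$ kill the Thom class of $\xi_+$. By \eqref{eq:A3}, so does $\Sq^{10}$. Hence $j_+^*t_+=w_{10}(\xi_+)=0$, which contradicts \eqref{eq:Bplus}.

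\item $(a,b)=(4,15)$ and $t_+=x_3^2x_9+x_5^3$. The class $\Sq^8t_+$ lies in $j_{+!}H^8(B_+)=A^8t_++A^5y$. As $A^8$ and $A^5$ are spanned by $x_3x_5$ and $x_5$, this class is divisible by $x_5$. But \eqref{eq:Sq} gives $\Sq^8t_+=x_3^2x_{17}+x_5x_9^2$.
\end{itemize}

\emph{Step 3: $y=x_9^2$.} By \eqref{eq:Bplus} we have $H^a(B_+)=A^a$ and $H^{a+1}(B_+)=A^{a+1}$. Hence
\[
\Sq^1y=j_{+!}(\Sq^1\theta)\in A^at_+,\qquad \Sq^2y\in A^{a+1}t_+ .
\]
If $t_+=0$, both classes vanish. If $t_+\ne0$, then $a=3$, and $\Sq^2y=0$ because $A^4=0$. In this case the integral class $j_{-!}(1)$ restricts to the Euler class of a bundle of odd rank, which is $2$-torsion. But $H^3(E_7;\ZZ)\cong H^3(B_-;\ZZ)\cong\ZZ$, so the integral class is zero. The class $\theta$, which is unique because $A^2=0$, is therefore the reduction of an integral class. So $\Sq^1y=0$ in this case too.

As $y\neq0$, Lemma~\ref{lem:list} gives $y=x_9^2$. Since $j_-^*j_{+!}=0$, this proves (a).

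\emph{Step 4: proof of (b) and (c).} The map $\partial$ sends $H^{18}(B_-)$ to $H^a(B_+)=A^a$, and $H^{19}(B_-)$ to $H^{a+1}(B_+)=A^{a+1}$. If $t_+\ne0$, then $A^{a+1}=0$, so $H^{19}(B_-)=j_-^*A^{19}$. If $t_+=0$, write $u_+=\delta\vartheta'$, and let $\theta'\in H^{b-1}(B_-)$ be the class of the restriction of $\vartheta'$. Then $\partial\theta'=1$, so
\begin{equation}\label{eq:Bminus}
H^{18}(B_-)=j_-^*A^{18}+A^a\theta',\qquad H^{19}(B_-)=j_-^*A^{19}+A^{a+1}\theta' .
\end{equation}
This proves (b).

In positive degrees below $34$, the cohomology of $F_-$ lies in degrees $b-1$, $17$ and $b+16\geq26$. This gives the first part of (c). By Lemma~\ref{lem:words}, the three basis elements restrict to the classes of $[u_+]$, $[u_-|u_+]$ and $[u_+|u_-|u_+]$. The first is $\sigma t_+$, which vanishes because $t_+$ is decomposable. The second vanishes because its degree is odd.

The third matters only when $b=10$, and then $t_+=0$. Adding the differentials of $[\vartheta'|u_-|u_+]$ and $[\vartheta'u_-|\vartheta']$ shows that $[u_+|u_-|u_+]$ is homologous to $[\vartheta'u_-\vartheta']$. This word represents the suspension of $j_{-!}(\theta'^2)$. By \eqref{eq:Bminus}, the class $j_{-!}(\theta'^2)$ lies in $A^{18}t_-+A^9j_{-!}\theta'$. It is therefore decomposable, and its suspension is zero.
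\end{proof}

\begin{prop}[periods $17$ and $34$]\label{prop:E7}
We have $d\neq17,34$.
\end{prop}

\begin{proof}
Suppose otherwise. The splitting is essential at $2$ on some simple factor. If that factor is $E_8$, then all generators of its loop homology other than the one of degree $34$ lie in $J$, by \eqref{eq:degrees}. By \eqref{eq:34}, the splitting then remains essential on the subgroup $E_7\subset E_8$. In either case we obtain a splitting of $E_7$ as in Lemma~\ref{lem:shape}. Write $R=H_*(\Omega E_7)$.

By Lemma~\ref{lem:shape}(a) and Proposition~\ref{prop:secondary}, we have
\begin{equation}\label{eq:final}
j_-^*(x_{27}+x)=\Sq^8c_{19}+\Sq^2c_{25}+\Sq^4\Sq^2c_{21}+(\Sq^9+\Sq^4\Sq^5)c_{18}
\end{equation}
with $x$ decomposable and $c_i\in H^i(B_-)$. We pull this relation back along the projection
\[
\rho\colon(F_-,\Omega E_7)\longrightarrow(B_-,*).
\]

The right-hand side pulls back to zero. To see this, consider $c_{19}$ first. The composite $F_-\to E_7$ is null-homotopic, so $\rho^*$ kills every product $j_-^*(c)\,c'$ of classes of positive degree. Thus $\rho^*c_{19}=0$ by Lemma~\ref{lem:shape}(b).

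For the other three classes we pass to homology. The group $P=H_*(F_-,\Omega E_7)$ is an $R$-module, and the boundary map $\partial\colon P_i\to R_{i-1}$ is $R$-linear. Since $\rho$ is invariant under the action of $\Omega E_7$, the map $\rho_*$ annihilates $R_{>0}P$. By Lemma~\ref{lem:shape}(c), $\partial$ is injective for $i=18,21,25$, and it is surjective for $2\le i\le27$. As $R_{17}=0$, we get $P_{18}=0$. By \eqref{eq:degrees}, $R$ has no generators in degrees $20$ and $24$. So $R_{20}$ and $R_{24}$ are spanned by products $rr'$ of elements of positive degree. Writing $r'=\partial z$, we have $rr'=\partial(rz)$. Hence $P_{21}$ and $P_{25}$ lie in $R_{>0}P$. It follows that $\rho_*$ vanishes in degrees $18$, $21$ and $25$. Dually, $\rho^*$ kills $c_{18}$, $c_{21}$ and $c_{25}$.

The left-hand side of \eqref{eq:final} pulls back to $\delta\sigma(x_{27}+x)=\delta\sigma x_{27}$, where
\[
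\delta\colon H^{26}(\Omega E_7)\to H^{27}(F_-,\Omega E_7)
\]
is the connecting homomorphism. This map is injective by Lemma~\ref{lem:shape}(c), and $\sigma x_{27}\neq0$ by Lemma~\ref{lem:generators}. We have reached a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Propositions~\ref{prop:small}, \ref{prop:E8} and~\ref{prop:E7} exclude all six periods allowed by Proposition~\ref{prop:periods}.
\end{proof}

Theorem~\ref{thm:E7} is the case $G=E_7$.

\section{Biquotients and flag manifolds}\label{sec:app}

The applications rest on one observation: the total space of a smooth fibre bundle with closed fibre over a double disk bundle is again a double disk bundle \cite[Proposition~3.1]{DGK}.

\begin{proof}[Proof of Corollary~\ref{cor:classification}]
One implication is the theorem of DeVito, Galaz-Garc\'ia and Kerin quoted in the introduction. Conversely, suppose that the Lie algebra is a sum of copies of $\mathfrak e_7$ and $\mathfrak e_8$. If the group is trivial, there is nothing to prove. Otherwise it is finitely covered by a group to which Theorem~\ref{thm:general} applies.
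\end{proof}

\begin{cor}\label{cor:quotients}
Let $G$ be a non-empty product of copies of $E_7$ and $E_8$, and let a compact Lie group $K$ act smoothly and freely on $G$. Then no closed manifold homotopy equivalent to $G/K$ is a double disk bundle.
\end{cor}

\begin{proof}
Pull back the principal bundle $G\to G/K$ along a smooth homotopy equivalence $M\to G/K$. The total space is a closed manifold homotopy equivalent to $G$, and it fibres over $M$.
\end{proof}

Corollary~\ref{cor:biquotients} is a special case. A biquotient inherits a metric of non-negative sectional curvature from a bi-invariant metric on $G$, and it is simply connected when $K$ is connected.

For generalised flag manifolds, which are the compact simply connected homogeneous K\"ahler manifolds, we obtain a complete answer.

\begin{cor}
Let $G$ be a compact simply connected Lie group, and let $C$ be the centraliser of a torus. Assume that $C$ contains no simple factor of $G$. Then $G/C$ is a double disk bundle if and only if $G$ has a simple factor other than $E_7$ and $E_8$. In particular, $E_7/(E_6\cdot S^1)$ is the only irreducible Hermitian symmetric space of compact type that is not a double disk bundle.
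\end{cor}

\begin{proof}
The condition is necessary by Corollary~\ref{cor:quotients}. Conversely, let $G_1$ be a simple factor other than $E_7$ and $E_8$. Then $G/C$ fibres over a flag manifold $G_1/C_1$ of positive dimension. Choose simple roots for which $C_1$ is a standard Levi subgroup, and pick one that is not a root of $C_1$. There is an inner involution of $G_1$ that acts by $-1$ on this root space and trivially on the other simple root spaces. It fixes $C_1$ pointwise. So $G_1/C_1$ fibres over a simply connected inner symmetric space of $G_1$. Such a space is a Grassmannian, $\mathrm{SO}(2n)/\mathrm U(n)$, $\mathrm{Sp}(n)/\mathrm U(n)$, or one of the five inner symmetric spaces of $G_2$, $F_4$ and $E_6$. Each of these admits an action of cohomogeneity one \cite{Kollross}, and hence is a double disk bundle.
\end{proof}

\end{document}
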